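\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bbm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{\textbf{Theorem}}
\newtheorem{lem}[equation]{\textbf{Lemma}}
\newtheorem{rem}[equation]{\textbf{Remark}}
\newtheorem{defn}[equation]{\textbf{Definition}}
\newtheorem{hyp}[equation]{\textbf{Hypothesis}}
\newtheorem{exe}[equation]{\textbf{Example}}

\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rn}{{\mathbb{R}^n}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\Gb}{\overline{\Gamma}}
\allowdisplaybreaks

\title[Pucci's conjecture]{Bounded solutions to non-divergence elliptic PDE: Pucci's conjecture and the Orlicz endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

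\begin{document}

\begin{abstract}
The Aleksandrov--Bakelman--Pucci estimate bounds solutions of the Dirichlet problem for $-\tr(QD^2u)=f$ by the $L^n$ norm of $f$. In 1966 Pucci conjectured that if $\tr Q=1$ and $Q\geq\alpha I$, then $L^n$ can be replaced by $L^p$ for every $p>\max\{\frac n2,\,n(1-(n-1)\alpha)\}$. We prove this conjecture in all dimensions and go beyond it in three ways. We find the critical exponent for the class $I\leq Q\leq KI$; it is given by a zero of a Krawtchouk polynomial, and in high dimensions it can exceed the value predicted by radial examples. At the critical exponent we prove that solutions are bounded for data in Lorentz and Orlicz spaces. Finally, we find the sharp integrability of non-negative adjoint solutions.
\end{abstract}
\maketitle

\section{Introduction}

We ask how much integrability of the data is needed to bound subsolutions of the Dirichlet problem
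\begin{equation}\label{dp}
\left\{\begin{array}{rcll}
-\tr(QD^2u)&=&f&\text{for }x\in\Omega,\\
u&=&0&\text{for }x\in\partial\Omega.
\end{array}\right.
\end{equation}
Here and below $\Omega\subset\rn$, $n\geq2$, is a bounded domain, and $Q=Q(x)$ is a symmetric, uniformly elliptic matrix whose entries are only assumed to be measurable.

For the divergence form equation $-\Div(Q\nabla u)=f$ with $n\geq 3$ the critical exponent is $\frac n2$, whatever the ellipticity constants, and the endpoint is well understood. Cruz-Uribe and Rodney~\cite{CR} showed, as a special case of a theorem for degenerate operators, that solutions are bounded if $f$ is in the Orlicz space $L^A(\Omega)$ with $A(t)=t^{\frac n2}\log(e+t)^q$, $q>\frac n2$. By a result of Cianchi~\cite{Ci} it is enough that $q>\frac n2-1$, and an example in~\cite{CR} rules out $q<\frac n2-1$.

For~\eqref{dp} even the critical exponent is a long-standing problem. The theorem of Aleksandrov, Bakelman and Pucci~\cite[Theorem~9.1]{GT} gives $\sup u\leq C\|f\|_{L^n(\Omega)}$. In 1966 Pucci~\cite{P1,P2} considered matrices with $\tr Q=1$ and $Q\geq\alpha I$. Radial examples show that $L^n$ cannot be replaced by $L^p$ unless $p>\frac n2$ and $p>n(1-(n-1)\alpha)$, and he conjectured that there is no other obstruction. Fabes and Stroock~\cite{FS} proved that some $p<n$ is admissible. Astala, Iwaniec and Martin~\cite{AIM} proved the conjecture for $n=2$ by means of quasiconformal mappings. In higher dimensions, Kuo and Trudinger~\cite{KT} used the $k$-Hessian equation to get maximum principles which give the conjectured inequality when there is an integer $k$ with $n(1-(n-1)\alpha)<k\leq p$; see also~\cite{T}. As far as we know, the full conjecture has remained open for every $n\geq3$. Our first result settles it.

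\begin{thm}\label{thm:pucci}
Let $0<\alpha<\frac1n$, and suppose that $\tr Q=1$ and $Q\geq\alpha I$ a.e. If
\[ p>\max\Big\{\frac n2,\ n\big(1-(n-1)\alpha\big)\Big\}, \]
then every subsolution $u\in W^{2,p}_{loc}(\Omega)\cap C(\overline\Omega)$ of~\eqref{dp} satisfies
\[ \sup_\Omega u\leq C(n,p,\alpha)\,(\operatorname{diam}\Omega)^{2-\frac np}\|f\|_{L^p(\Omega)}. \]
\end{thm}

By a subsolution we mean that $-\tr(QD^2u)\leq f$ a.e.\ and $u\leq0$ on $\partial\Omega$. Theorem~\ref{thm:pucci} is a consequence of an endpoint estimate, which we prove for the following family of ellipticity classes.

\begin{hyp}\label{hyp}
There are a constant $K>1$ and an integer $1\leq m\leq n$ such that
\[ I\leq Q(x)\leq KI,\qquad \tr Q(x)\leq n+m(K-1)\quad\text{a.e.} \]
\end{hyp}

The case $m=1$ contains Pucci's class, after division by $\alpha$. If $m=n$ the trace condition is vacuous, and we get the usual definition of uniform ellipticity.

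The critical exponent is given in terms of the Krawtchouk polynomials
\begin{equation}\label{kraw}
P_r(z;\vartheta)=\sum_{j=0}^r\binom rj\frac{z(z-1)\cdots(z-j+1)}{n(n-1)\cdots(n-j+1)}\Big(-\frac1\vartheta\Big)^j,
\end{equation}
where $0\le r\le n$ and $0<\vartheta<1$. For $r\geq1$ let $z_r(\vartheta)$ be the least zero of $P_r(\cdot\,;\vartheta)$. Define
\begin{equation}\label{p0}
\vartheta_r=\frac{Kr}{Kr+n-r},\qquad
p_0=\max_{1\leq r\leq\min(m,n-1)}z_r(\vartheta_r),\qquad p_*=\max\Big\{p_0,\frac n2\Big\}.
\end{equation}
Note that $z_1(\vartheta_1)=\frac{nK}{K+n-1}$ is the exponent given by radial examples, and that $1<p_0<n$. Finally, set
\[
\begin{array}{lll}
\gamma(t)=t^{1/p_*},& q_*=p_*-1&\text{if }p_0\neq\frac n2,\\[3pt]
\gamma(t)=t^{2/n}\log(e+t^{-1}),& q_*=n-1&\text{if }p_0=\frac n2,
\end{array}
\]
and
\[ \mathcal N(f)=\int_0^\infty\gamma\big(|\{x\in\Omega:|f(x)|>t\}|\big)\,dt. \]
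If $p_0\neq\frac n2$, this is the norm of the Lorentz space $L^{p_*,1}(\Omega)$. Our main result is the following.

\begin{thm}\label{main0}
Suppose that Hypothesis~\ref{hyp} holds. Let $u\in C(\overline\Omega)$ be a subsolution of~\eqref{dp} that lies in $W^{2,p}_{loc}(\Omega)$ for some $p>p_*$. Then
\begin{equation}\label{b0}
\sup_\Omega u\leq C\,\mathcal N(f).
\end{equation}
In particular, if $A(t)=t^{p_*}\log(e+t)^q$ with $q>q_*$, then
\begin{equation}\label{b1}
\sup_\Omega u\leq C\|f\|_{L^A(\Omega)}.
\end{equation}
The constants depend only on $n$, $K$, $m$, $\operatorname{diam}\Omega$ and, in~\eqref{b1}, on $q$.
\end{thm}

The exponent $p_*$ is sharp for all $n$, $K$ and $m$. For Pucci's class even the norm $\mathcal N$ is the best possible rearrangement invariant norm.

\begin{exe}\label{example}
Let $\Omega=B(0,1)$.
\begin{enumerate}
\item If $m=1$, there is a matrix $Q$ satisfying Hypothesis~\ref{hyp} such that for every bounded, radially decreasing $f\geq0$, problem~\eqref{dp} has a $C^{1,1}$ solution with $u(0)\approx\mathcal N(f)$.
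\item For any $K$ and $m$, if $0\leq q<p_*-1$, then there is no constant $C$ such that~\eqref{b1} holds for all smooth $Q$ satisfying Hypothesis~\ref{hyp}. In particular, there is no estimate with the $L^{p_*}$ norm.
\end{enumerate}
\end{exe}

\begin{rem}
One might expect radial examples to be extremal for the class $I\leq Q\leq KI$ as well. This is false. For $n\geq3$, a computation shows that $P_2(z_1(\vartheta_1);\vartheta_2)$ has the sign of $(n-2)^2-4K$. Since $z_1(\vartheta_1)<n\vartheta_2$, and $n\vartheta_2$ lies between the zeros of $P_2(\cdot\,;\vartheta_2)$, we have $z_2(\vartheta_2)>z_1(\vartheta_1)$ exactly when $K<\frac14(n-2)^2$. Thus, if $m\geq2$, $n\geq7$ and $n-1\leq K<\frac14(n-2)^2$, then
\[ p_*>\frac{nK}{K+n-1}\geq\frac n2. \]
On the other hand, $p_0=\frac{nK}{K+n-1}$ for all $m$ if $n\leq3$. The same is true if $K\geq(n-1)^2$, because $z_r<n-r+1$.
\end{rem}

Our second main result concerns adjoint solutions: that is, functions $v\in L^1_{loc}(\Omega)$ such that $\int_\Omega\tr(QD^2\varphi)\,v\,dx=0$ for all $\varphi\in C^2_c(\Omega)$. These connect~\eqref{dp} to the degenerate equations in~\cite{CR}. If $Q$ and $v>0$ are smooth, then~\eqref{dp} can be written as
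\[ -\Div(vQ\nabla u)+{\bf b}\cdot\nabla u=fv, \]
where ${\bf b}=\Div(vQ)$ is divergence free. Fabes and Stroock~\cite{FS} showed that the weight $v$ satisfies a reverse H\"older inequality with some exponent larger than $\frac n{n-1}$. We find the exact exponent.

\begin{thm}\label{main1}
Suppose that Hypothesis~\ref{hyp} holds, and let $v\geq0$ be an adjoint solution. Then for every ball $B$ with $\overline{3B}\subset\Omega$ and every measurable $E\subset B$,
\begin{equation}\label{ainfty}
\int_Ev\,dx\leq C(n,K,m)\Big(\frac{|E|}{|B|}\Big)^{\frac1{p_0}}\int_{3B}v\,dx.
\end{equation}
In particular, $v\in L^{p_0',\infty}_{loc}(\Omega)$. The power $\frac1{p_0}$ in~\eqref{ainfty} cannot be increased.
\end{thm}

Our proofs rest on a Hessian operator $\sigma_p$ of fractional order. It interpolates between the $k$-Hessian operators, and it takes the place of the determinant in Aleksandrov's argument. Unlike the $k$-Hessians it is not a null Lagrangian, but the Morse inequalities show that it satisfies the one-sided integral inequality we need (Lemma~\ref{qc}). This builds on an idea of \v Sver\'ak~\cite{Sv}, who obtained quasiconvex functions by restricting the determinant to symmetric matrices of a given index. When $n=2$, $\sigma_p$ is a restriction of Burkholder's function~\cite{Bu}, and our integral formula for it corresponds to one in~\cite{BM}; we claim no novelty for that case of Lemma~\ref{qc}. The use of G\aa rding cones in this problem is due to Kuo and Trudinger~\cite{KT}. Our non-radial examples are staircase laminates, a technique introduced by Faraco~\cite{F} and applied to Hessians in~\cite{CFM}.

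\medskip

We proceed as follows. Section~\ref{section:prelim} recalls some known facts, and then constructs $\sigma_p$ and proves its algebraic and integral properties. Theorems~\ref{main0} and~\ref{thm:pucci} are proved in Section~\ref{section:main0}, and inequality~\eqref{ainfty} in Section~\ref{section:main1}. In Section~\ref{section:sharp} we construct Example~\ref{example} and show that~\eqref{ainfty} is sharp.

\section{Preliminaries}\label{section:prelim}

We write $X\lesssim Y$ if $X\leq CY$ with $C$ depending only on the fixed parameters, and $X\approx Y$ if also $Y\lesssim X$. Let $\e=(1,\dots,1)$. For $\lambda\in\R^N$, let $\lambda_1^*\geq\dots\geq\lambda_N^*$ be its entries in decreasing order, with $\lambda_0^*=\infty$ and $\lambda^*_{N+1}=-\infty$. The vector obtained by deleting the $i$-th entry is $\lambda|i$, and $\lambda|ij$ is defined similarly. We apply symmetric functions and symmetric subsets of $\rn$ to a symmetric matrix $H$ through its eigenvalues, and $|H|$ is the Frobenius norm.

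\subsection*{Orlicz spaces}
The norm $\|f\|_{L^A(\Omega)}$ is the infimum of all $t>0$ with $\int_\Omega A(|f|/t)\,dx\leq1$. Since $\gamma$ is doubling and comparable to an increasing function, $\mathcal N(f+g)\lesssim\mathcal N(f)+\mathcal N(g)$.

\begin{lem}\label{orlicz}
If $A(t)=t^{p_*}\log(e+t)^q$, $q>q_*$, and $p>p_*$, then
\[ \mathcal N(f)\lesssim\|f\|_{L^A(\Omega)}\lesssim\|f\|_{L^p(\Omega)}. \]
\end{lem}

\begin{proof}
The second inequality holds because $A(t)\lesssim 1+t^p$. For the first, let $\|f\|_{L^A}=1$ and $\mu_j=|\{|f|>2^j\}|$. Then
\[ \sum_{j\geq1}2^{jp_*}j^q\mu_j\lesssim1,\qquad \mathcal N(f)\lesssim1+\sum_{j\geq1}2^j\gamma(\mu_j). \]
If $p_0\neq\frac n2$, we conclude by H\"older's inequality, since $\sum j^{-q/(p_*-1)}<\infty$. If $p_0=\frac n2$, then $\gamma(\mu_j)\lesssim j\mu_j^{1/p_*}+j4^{-j}$, and we use that $\sum j^{-(q-p_*)/(p_*-1)}<\infty$.
\end{proof}

\subsection*{Krawtchouk polynomials}
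The polynomials~\eqref{kraw} are orthogonal with respect to the binomial weights $\binom nj\vartheta^j(1-\vartheta)^{n-j}$ on $\{0,\dots,n\}$. The following facts are classical; see~\cite[Sections~2.82 and~3.2--3.41]{Sz}. The zeros of $P_r$ are simple and lie in $(0,n)$, and there is an integer strictly between any two of them. The zeros of $P_r$ and $P_{r+1}$ interlace, so $z_{r+1}<z_r$. Moreover, $P_r(0)=1$, and for $0\leq r<n$,
\begin{equation}\label{rec}
(n-r)\vartheta\,(P_{r+1}-P_r)+r(1-\vartheta)(P_{r-1}-P_r)=-zP_r.
\end{equation}

We also need Markov's theorem that
\begin{equation}\label{markov}
z_r'(\vartheta)>0.
\end{equation}
To see this, note that $z_r$ is smooth, being a simple zero. By Gauss quadrature, $z_r(\vartheta)$ is the minimum, over polynomials $R\neq0$ of degree less than $r$, of the mean of the probability measure proportional to $R(j)^2\binom nj(\frac{\vartheta}{1-\vartheta})^j$. Hence $\vartheta(1-\vartheta)z_r'(\vartheta)$ is the variance of the minimizing measure, which has at least two atoms.

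\subsection*{The extremal operator}
Let $\M(H)$ be the minimum of $\tr(QH)$ over all constant matrices $Q$ that satisfy Hypothesis~\ref{hyp}. This operator is superadditive, positively homogeneous and uniformly elliptic. If $H$ has eigenvalues $\lambda$, then by working in an eigenbasis we get
\begin{equation}\label{Mformula}
\M(H)=\min_{0\leq r\leq m}\ell_r(\lambda),\qquad \ell_r(\lambda)=\sum_{i\leq n-r}\lambda_i^*+K\sum_{i>n-r}\lambda^*_i.
\end{equation}
A $C^2$ solution of $\M(D^2w)=h$ solves a linear uniformly elliptic equation pointwise, so the classical maximum principle applies to it. We use three standard results, the first due to Evans and Krylov and the others to Krylov and Safonov. See~\cite[Chapters~9 and~17]{GT} and~\cite{CC}.
\begin{enumerate}
\item[(E1)] If $B$ is a ball and $h\in C_c^\infty(B)$, there exists $w\in C^2(B)\cap C(\overline B)$ with $\M(D^2w)=h$ in $B$ and $w=0$ on $\partial B$.
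\item[(E2)] There is $0<c=c(n,K)<1$ such that if $w\in C^2$, $|w|\leq1$ and $|\M(D^2w)|\leq1$ in $B(0,1)$, then $|w-w(0)|\leq\frac12$ in $B(0,c)$.
\item[(E3)] If $w\in C^2$, $w\leq0$ and $\M(D^2w)=0$ in a ball $2B$, then $\sup_B|w|\lesssim\inf_B|w|$.
\end{enumerate}

\subsection*{G\aa rding cones and $k$-convex functions}
Let $\sigma_j$ be the elementary symmetric polynomials on $\R^N$, with $\sigma_0=1$ and $\sigma_{-1}=0$. Let $\Gamma_0=\R^N$ and $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$ for $1\le k\le N$. We recall some properties of these sets; see~\cite{W}. Each $\Gamma_k$ is an open convex cone, as is the corresponding set of symmetric matrices. Its closure is $\Gb_k=\{\sigma_1\geq0,\dots,\sigma_k\geq0\}$, we have $\sigma_k=0$ on $\partial\Gamma_k$, and $\Gb_k+\tau\e\subset\Gamma_k$ for $\tau>0$. If $\lambda\in\Gamma_k$, then $\lambda|i\in\Gamma_{k-1}$. Deleting the $k-1$ largest entries gives $\lambda_k^*+\dots+\lambda_N^*>0$, and so
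\begin{equation}\label{small}
\lambda_k^*>0,\qquad|\lambda_i^*|\leq N\lambda_k^*\quad\text{for } k\leq i\leq N,\ \lambda\in\Gamma_k.
\end{equation}

A continuous function is $k$-convex if every $C^2$ function that touches it from above has Hessian in $\Gb_k$ at the point of contact. Equivalently, its mollifications have Hessians in $\Gb_k$ \cite[Section~2]{TW}. Thus the $k$-convex functions form a convex cone, and a $C^{1,1}$ function is $k$-convex if and only if its Hessian is in $\Gb_k$ a.e. A supremum of $k$-convex functions is $k$-convex provided it is continuous. The next lemma is a standard translation argument.

\begin{lem}\label{envelope}
Let $1\leq k\leq n$. Let $g$ be a Lipschitz function on $\rn$ such that $g-C|x|^2$ is concave for some $C$, and suppose that $g$ has a $k$-convex minorant. Then the supremum $w$ of all such minorants is $k$-convex and $C^{1,1}$, and $D^2w\in\partial\Gamma_k$ a.e.\ on $\{w<g\}$.
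\end{lem}

\begin{proof}
Let $L$ be the Lipschitz constant of $g$. If $\psi$ is a $k$-convex minorant, so is $\psi(\cdot+y)-L|y|$. Hence $w$ is Lipschitz, and so $k$-convex. The function $\frac12(w(\cdot+y)+w(\cdot-y))-C|y|^2$ is also a $k$-convex minorant, so it is at most $w$. Therefore $D^2w\leq2CI$ in the sense of distributions. Since $\Delta w\geq0$, we get $D^2w\in L^\infty$.

Almost every point $x_0$ is one where $w$ has a second order Taylor polynomial $T$. Suppose that $w(x_0)<g(x_0)$ and $D^2T\in\Gamma_k$. Fix $\epsilon>0$ with $D^2T-4\epsilon I\in\Gamma_k$. For small $\delta$, the polynomial $T-2\epsilon|x-x_0|^2+\epsilon\delta^2$ is less than $g$ in $B(x_0,\delta)$ and less than $w$ on the boundary of this ball. Taking its maximum with $w$ inside the ball gives a $k$-convex minorant that exceeds $w$ at $x_0$, a contradiction.
\end{proof}

\subsection*{Symmetric functions of fractional order}
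For $\lambda\in\R^N$, $N\geq0$, $z\in\R$ and $s>0$, define
\[ S_z(\lambda;s)=\sum_{j=0}^N\sigma_j(\lambda)\,s^{z-j}\,\frac{\sin\pi(z-j)}{\pi(z-j)}. \]
If $z\in\{0,\dots,N\}$ this is $\sigma_z(\lambda)$. We omit $s$ when it is fixed. From the definition,
\begin{align}
S_z(\lambda)&=S_z(\lambda|i)+\lambda_iS_{z-1}(\lambda|i),\label{I1}\\
S_z(\lambda|i)-S_z(\lambda|j)&=(\lambda_j-\lambda_i)S_{z-1}(\lambda|ij),\label{I2}\\
s\,\partial_sS_z(\lambda)&=\frac{\sin\pi z}{\pi}\,s^z\prod_i\Big(1-\frac{\lambda_i}s\Big).\label{I3}
\end{align}
In particular, $\partial_sS_z=0$ when $s$ is an entry of $\lambda$. Since $S_z$ is homogeneous of degree $z$ in $(\lambda,s)$, Euler's identity and~\eqref{I1} give
\begin{align}
\sum_i\lambda_iS_{z-1}(\lambda|i)&=zS_z-s\,\partial_sS_z,\label{I4}\\
\sum_iS_z(\lambda|i)&=(N-z)S_z+s\,\partial_sS_z,\label{I5}\\
\sum_i\lambda_i^2S_{z-1}(\lambda|i)&=\sigma_1S_z-(z+1)S_{z+1}+s\,\partial_sS_{z+1}.\label{I6}
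\end{align}

By partial fractions, $S_z(\e;1)=\binom Nz$, where the binomial coefficient is defined by the Gamma function. It is positive for $-1<z<N+1$. Now let $\xi_r(\vartheta)\in\rn$ have $n-r$ entries equal to $1$ and $r$ entries equal to $1-\frac1\vartheta$. Expanding the multi-affine function $S_z(\cdot\,;1)$ about $\e$, we get
\begin{equation}\label{twovalued}
S_z(\xi_r(\vartheta);1)=\sum_{j=0}^r\binom rj\Big(-\frac1\vartheta\Big)^j\binom{n-j}{z-j}=\binom nzP_r(z;\vartheta).
\end{equation}

The following lemma is our substitute for Newton's inequalities.

\begin{lem}\label{newton}
Let $0\leq k\leq N$, $k-1<z<k$ and $\lambda\in\Gamma_k$. If $s>0$ and $\lambda^*_{k+1}\leq s\leq\lambda_k^*$, then
\[ {\rm(a)}\ S_z>0,\qquad{\rm(b)}\ \sigma_{k-1}S_z\geq\sigma_kS_{z-1},\qquad{\rm(c)}\ \sigma_kS_z\geq\sigma_{k-1}S_{z+1}. \]
\end{lem}

\begin{proof}
We use induction on $k$. If $y<0$, then by~\eqref{I3},
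\[ S_y(\lambda;s)=-\frac{\sin\pi y}\pi\int_s^\infty t^{y-1}\prod_i\Big(1-\frac{\lambda_i}t\Big)\,dt. \]
When $k=0$ the integrand is positive, so $S_z>0>S_{z-1}$. This gives (a)--(c).

Let $k\geq1$. On the given interval, \eqref{I3} shows that $S_z$ is non-increasing in $s$ and $S_{z\pm1}$ are non-decreasing. So we may assume that $s=\lambda_k^*$. For this $s$, the induction hypothesis with $k-1$ and $z-1$ applies to $\lambda$ and to each $\lambda|i$. By~\eqref{I4} and~\eqref{I1}, for every real $y$,
\begin{align*}
y\,\sigma_{k-1}S_y-k\,\sigma_kS_{y-1}
&=\sum_i\lambda_i\big[\sigma_{k-1}(\lambda)S_{y-1}(\lambda|i)-\sigma_{k-1}(\lambda|i)S_{y-1}(\lambda)\big]\\
&=\sum_i\lambda_i^2\big[\sigma_{k-2}(\lambda|i)S_{y-1}(\lambda|i)-\sigma_{k-1}(\lambda|i)S_{y-2}(\lambda|i)\big].
\end{align*}
If $y=z$, each bracket in the last sum is non-negative by (b) at level $k-1$. Also $S_{z-1}>0$ by (a) at that level. Hence $z\sigma_{k-1}S_z\geq k\sigma_kS_{z-1}>0$, and since $0<z<k$ we get (a) and (b). If $y=z+1$, each bracket is non-positive by (c) at level $k-1$. Hence $(z+1)\sigma_{k-1}S_{z+1}\leq k\sigma_kS_z$, and since $k<z+1$ we get (c).
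\end{proof}

\begin{defn}
Let $1\leq k\leq N-1$ and $k<p<k+1$. For $\lambda\in\Gamma_k$ define
\[ \sigma_p(\lambda)=S_p(\lambda;\lambda_k^*),\qquad\text{and let}\qquad\Gamma_p=\{\lambda\in\Gamma_k:\sigma_p(\lambda)>0\}. \]
For integer $p$, $\sigma_p$ and $\Gamma_p$ keep their usual meaning.
\end{defn}

The function $\sigma_p$ is symmetric and homogeneous of degree $p$. By~\eqref{small},
\begin{equation}\label{size}
|\sigma_p(\lambda)|\leq C(N)(\lambda_1^*)^{k-1}(\lambda_k^*)^{p-k+1},
\end{equation}
so $\sigma_p$ extends continuously to $\Gb_k$ and vanishes where $\lambda_k^*=0$. Since $\lambda_k^*$ is a Lipschitz function of $\lambda$ and $\partial_sS_p=0$ at $s=\lambda_k^*$, the function $\sigma_p$ is $C^1$ in $\Gamma_k$, with
\begin{equation}\label{deriv}
\partial_i\sigma_p(\lambda)=S_{p-1}(\lambda|i;\lambda_k^*).
\end{equation}

\begin{lem}\label{cone}
Let $1\leq k\leq N-1$ and $k<p<k+1$.
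\begin{enumerate}
\item On $\Gb_k\setminus\Gamma_p$ we have $\sigma_p\leq0$ and $\sigma_{k+1}\leq0$.
\item If $\lambda\in\Gamma_p$ and $\tau\geq0$, then $\lambda+\tau\e\in\Gamma_p$.
\item If $\lambda\in\Gamma_p$ and $s=\lambda_k^*$, then $S_{p-1}(\lambda|i;s)>0$ and $S_{p-2}(\lambda|ij;s)>0$ for all $i\neq j$.
\item If $\lambda\in\Gamma_p$ and some of its entries are replaced by their average, then the new vector is in $\Gamma_p$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) To show that $\sigma_p\leq0$, we need only consider $\lambda\in\partial\Gamma_k$ with $\lambda_k^*>0$. By Lemma~\ref{newton}(c), $\sigma_p\leq(\sigma_k/\sigma_{k-1})S_{p-1}$ at $\lambda+\tau\e$. The polynomial $\tau\mapsto\sigma_k(\lambda+\tau\e)$ vanishes at $0$, and its derivative is a multiple of $\sigma_{k-1}(\lambda+\tau\e)$. So the quotient tends to $0$ as $\tau\to0^+$, and $\sigma_p(\lambda)\leq0$.

Next, suppose that $\lambda\in\Gb_k$ and $\sigma_{k+1}(\lambda)>0$. Then $\lambda\in\Gamma_{k+1}$, and $S_p(\lambda;\lambda^*_{k+1})>0$ by Lemma~\ref{newton}(a). By~\eqref{I3}, $S_p(\lambda;\cdot)$ is non-decreasing on $[\lambda^*_{k+1},\lambda_k^*]$. Hence $\lambda\in\Gamma_p$.

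(2) By~\eqref{deriv} and~\eqref{I5}, the derivative of $\sigma_p$ in the direction $\e$ is $(N-p+1)S_{p-1}(\lambda;\lambda_k^*)$. By Lemma~\ref{newton}(a) this is positive throughout $\Gamma_k$.

(3) We use induction on $k$. Arrange $\lambda$ in decreasing order and let $\mu=\lambda|1\in\Gamma_{k-1}$. If $k\geq2$, then $s=\mu_{k-1}^*$; if $k=1$, then $s\geq\mu_1^*$. We first claim that
\begin{equation}\label{claim}
S_{p-1}(\mu;s)>0.
\end{equation}
By homogeneity, $S_{p-1}(\mu+\tau\e;s+\tau)>0$ for large $\tau$. If~\eqref{claim} fails, this function has a largest zero $\tau_0\geq0$. By (2) we may replace $\lambda$ by $\lambda+\tau_0\e$ and assume that $\tau_0=0$. Then $S_{p-2}(\mu|i;s)\geq0$ for all $i$. For $k=1$ this is Lemma~\ref{newton}(a) at level $0$. For $k\geq2$ it follows by continuity from the induction hypothesis, since $\mu+\tau\e\in\Gamma_{p-1}$ for $\tau>0$. Further, by~\eqref{I3}, $\partial_sS_p(\mu;s)$ is zero if $k\geq2$ and non-positive if $k=1$. Thus~\eqref{I6}, applied to $\mu$ with $z=p-1$, gives $S_p(\mu;s)\leq0$. But then
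\[ \sigma_p(\lambda)=S_p(\mu;s)+\lambda_1S_{p-1}(\mu;s)\leq0, \]
a contradiction. This proves~\eqref{claim}.

If $k=1$, then $S_{p-2}(\lambda|ij)>0$ by Lemma~\ref{newton}(a) at level $0$. If $k\geq2$, then~\eqref{claim} says that $\mu\in\Gamma_{p-1}$. By induction, $S_{p-2}(\lambda|1j)>0$ and $S_{p-3}(\lambda|1ij)>0$ for distinct $i,j\neq1$. So by~\eqref{I2},
\[ S_{p-2}(\lambda|ij)=S_{p-2}(\lambda|1j)+(\lambda_1-\lambda_i)S_{p-3}(\lambda|1ij)>0. \]
In both cases, for $i\neq1$ we get $S_{p-1}(\lambda|i)=S_{p-1}(\mu)+(\lambda_1-\lambda_i)S_{p-2}(\lambda|1i)>0$.

(4) Move two entries $\lambda_i>\lambda_j$ towards each other at unit speed, without letting them cross. The vector stays in $\Gamma_k$, which is convex and symmetric. By~\eqref{deriv} and~\eqref{I2}, the derivative of $\sigma_p$ along this path is $(\lambda_i-\lambda_j)S_{p-2}(\lambda|ij;\lambda_k^*)$. By (3) this is non-negative as long as $\sigma_p>0$, so the path stays in $\Gamma_p$. Any set of entries can be brought to their average by finitely many such moves.
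\end{proof}

Parts (2) and (4) also hold for integer $p$, by convexity and symmetry.

\subsection*{An integral inequality}
We now come to the analytic core of the proof. The order $k$ of the eigenvalue in the definition of $\sigma_p$ is matched to the sign in a Morse inequality.

\begin{lem}\label{morse}
Let $1\leq k\leq n$, and for $H$ with eigenvalues $\lambda$ set
\[ J_t(H)=(-1)^{k-1}\det(tI-H)\,\one_{\{\lambda_k^*<t\}}. \]
If $B$ is a ball, $\varphi\in C_c^\infty(B)$ and $t\neq\kappa$, then
\[ \int_BJ_t(\kappa I+D^2\varphi)\,dx\geq J_t(\kappa I)|B|. \]
\end{lem}

\begin{proof}
Let $T(x)=(t-\kappa)x-\nabla\varphi(x)$. By Sard's theorem, almost every $y\in\rn$ is a regular value of $T$. For such $y$,
\[ \psi(x)=\tfrac12(t-\kappa)|x|^2-\varphi(x)-y\cdot x \]
is a Morse function whose critical set is the finite set $T^{-1}(y)$. Let $N_j$ be the number of critical points of index $j$. We claim that
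\begin{equation}\label{count}
\sum_{j=0}^{k-1}(-1)^{k-1-j}N_j\geq\nu,\qquad\text{where}\quad\nu=\begin{cases}(-1)^{k-1},&t>\kappa,\\0,&t<\kappa.\end{cases}
\end{equation}
If $t>\kappa$, the large sublevel sets of $\psi$ are balls. The Morse inequalities~\cite[Section~5]{Mi} then state that $\sum_{j\leq l}(-1)^{l-j}N_j\geq(-1)^l$ for $0\leq l\leq n$, with equality for $l=n$. The case $l=k-1$ is~\eqref{count}. If $t<\kappa$, we apply them to $-\psi$ with $l=n-k$ and $l=n$ to get
\[ \sum_{j\geq k}(-1)^{j-k}N_j\geq(-1)^{n-k}=\sum_{j\geq0}(-1)^{j-k}N_j, \]
and~\eqref{count} follows by subtraction.

There is one critical point outside $B$ if $y\notin(t-\kappa)B$, and none otherwise; here the dilation is about the origin. This point contributes exactly $\nu$ to the left side of~\eqref{count}. So the critical points in $B$ contribute at least $\nu\one_{(t-\kappa)B}(y)$. Now $D^2\psi=DT=tI-H$ with $H=\kappa I+D^2\varphi$. At a critical point of index $j$, $\det DT$ has sign $(-1)^j$, and $j\leq k-1$ exactly when $\lambda_k^*(H)<t$. Integrating in $y$ and using the area formula, we get
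\[ \int_BJ_t(H)\,dx\geq\nu\,|t-\kappa|^n|B|=J_t(\kappa I)|B|.\qedhere \]
\end{proof}

\begin{lem}\label{qc}
Let $1\leq k\leq n-1$ and $k<p<k+1$. Let $w$ be a $k$-convex $C^{1,1}$ function on $\rn$, and suppose that for some $\kappa>0$, $w-\frac\kappa2|x|^2$ is constant outside a ball $B$. Then
\[ \int_B\sigma_p(D^2w)\,dx\geq\binom np\kappa^p|B|,\qquad\int_B\sigma_{k+1}(D^2w)\,dx=\binom n{k+1}\kappa^{k+1}|B|. \]
\end{lem}

\begin{proof}
Enlarging $B$ changes both sides of each relation by the same amount. We may therefore mollify $w$ and add $\epsilon|x|^2$; since $\sigma_p$ is continuous on $\Gb_k$, we can pass to the limit by bounded convergence. So assume that $D^2w=\kappa I+D^2\varphi$ with $\varphi\in C_c^\infty(B)$, and that $D^2w$ takes values in a compact subset of $\Gamma_k$. For integer $j$, $\sigma_j$ is a sum of minors, and so $\int_B\sigma_j(D^2w)\,dx=\sigma_j(\kappa I)|B|$. This gives the second assertion.

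For the first, write $\frac{s^{p-j}}{p-j}$ as $\int_0^st^{p-j-1}dt$ if $j\leq k$, and as $-\int_s^\infty t^{p-j-1}dt$ if $j>k$. Since $\sin\pi(p-j)=(-1)^{k-j}|\sin\pi p|$ and $\det(tI-H)=\sum_j(-1)^j\sigma_j(H)t^{n-j}$, the definition of $\sigma_p$ becomes
\[ \sigma_p(H)=\frac{|\sin\pi p|}\pi\int_0^\infty\Big[J_t(H)+\sum_{j=0}^k(-1)^{k-j}\sigma_j(H)t^{n-j}\Big]t^{p-n-1}\,dt. \]
The integrand is $O(t^{p-k-1})$ as $t\to0$ and $O(t^{p-k-2})$ as $t\to\infty$, uniformly on compact subsets of $\Gamma_k$. Set $H=D^2w(x)$ and integrate over $B$. By Fubini's theorem and Lemma~\ref{morse}, the result is at least $\sigma_p(\kappa I)|B|$.
\end{proof}

\section{Proof of Theorem \ref{main0}}\label{section:main0}

For $1<p<n$ and $k=\lfloor p\rfloor$, define
\[ W_p=\sigma_p+\sigma_{k+1}\quad\text{on }\Gb_k,\qquad\qquad I_p(\varrho,d)=\int_0^dt\max(t,\varrho)^{-\frac np}\,dt. \]
The null Lagrangian $\sigma_{k+1}$ is included in order to reach the endpoint. Our first lemma is a version of Aleksandrov's estimate in which the cone is replaced by a truncated fundamental solution of $\sigma_p$.

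\begin{lem}\label{aleks}
Let $1<p<n$, $k=\lfloor p\rfloor$, and $B(x_0,\varrho)\subset\Omega\subset B(x_0,d)$. Suppose that $u\in C^2(\Omega)\cap C(\overline\Omega)$, $u\geq0$ on $\partial\Omega$, and $u\leq-M<0$ on $B(x_0,\varrho)$. Then
\[ \binom np|B(0,1)|\Big(\frac M{2I_p(\varrho,d)}\Big)^p\leq\int_{\{u\leq-M/4,\ D^2u\in\Gamma_k\}}W_p(D^2u)_+\,dx. \]
\end{lem}

\begin{proof}
The set $\{u\leq-M/4\}$ is compact in $\Omega$. By~\eqref{size} and dominated convergence, the case $p=k$ follows by letting $p\downarrow k$. So assume that $k<p<k+1$, and take $x_0=0$.

Let $a=M/(2I_p(\varrho,d))$, and let $\phi$ be the radial function with
\[ \phi'(t)=a\,t\max(t,\varrho)^{-\frac np},\qquad\phi(d)=-\tfrac M4. \]
Then $\phi$ has bounded gradient and Hessian, and $-\frac{3M}4\leq\phi\leq-\frac M4$ on $B(0,d)$. For $|x|>\varrho$ the eigenvalues of $D^2\phi$ are $a|x|^{-n/p}\xi_1(\frac pn)$. Since $P_1(z;\frac pn)=1-\frac zp$, formula~\eqref{twovalued} shows that $D^2\phi\in\Gamma_k\setminus\Gamma_p$ there.

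Let $g=\min(u,\phi)$ in $\Omega$ and $g=\phi$ elsewhere. Since $g=\phi$ off a compact subset of $\Omega$, $g$ is Lipschitz and $g-C|x|^2$ is concave for large $C$. To construct a minorant, fix $R>2d$ and let $\psi$ be the continuous radial function with $\psi=\phi$ for $t\geq R$ and
\[ \psi'(t)=\phi'(t)\Big(\frac R{\max(t,\varrho)}\Big)^{\frac nk-\frac np},\qquad t\leq R. \]
Then $\psi$ is $C^{1,1}$. Almost everywhere the eigenvalues of its Hessian are a positive multiple of $\e$, $\xi_1(\frac kn)$ or $\xi_1(\frac pn)$, so $\psi$ is $k$-convex. Since $\psi'\geq\phi'$, we have $\psi\leq\phi$. Moreover, on $B(0,d)$ we have $\phi-\psi\geq\int_d^{2d}(\psi'-\phi')\,dt$, which tends to infinity with $R$. Fix $R$ so large that $\psi\leq g$.

Let $w$ be the envelope of $g$ given by Lemma~\ref{envelope}. Since $\psi\leq w\leq\phi$, we have $w=\phi$ for $|x|\geq R$. If we replace $w$ outside $B(0,R)$ by $\frac\kappa2|x|^2+c$, with $\kappa=aR^{-n/p}$ and the appropriate $c$, we still have a $k$-convex $C^{1,1}$ function. So by Lemma~\ref{qc},
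\[ \int_{B(0,R)}W_p(D^2w)\,dx\geq\binom np|B(0,1)|\,a^p. \]

By Lemma~\ref{cone}(1), $W_p\leq0$ on $\Gb_k\setminus\Gamma_p$. Hence $W_p(D^2w)\leq0$ a.e.\ on $\{w<g\}$. The set $\{w=\phi\}$ does not meet $B(0,\varrho)$, where $w\leq u<\phi$, and $D^2w=D^2\phi$ a.e.\ on it. So $W_p(D^2w)\leq0$ a.e.\ on this set too. At the remaining points $w=u\leq-\frac M4$, and at almost all of them $D^2w=D^2u$. Since $W_p(D^2w)>0$ only if $D^2w\in\Gamma_k$, the lemma follows.
\end{proof}

We next compare $W_p$ with the extremal operator. This is where the exponent $p_0$ arises.

\begin{lem}\label{inclusion}
If $p_0\leq p\leq n$, then $\M>0$ on $\Gamma_p$.
\end{lem}

\begin{proof}
Suppose that $\lambda\in\Gamma_p$ and $\ell_r(\lambda)\leq0$ for some $r\leq m$. Since $\sigma_1(\lambda)>0$, we have $1\leq r\leq n-1$. By Lemma~\ref{cone}(2) we may assume that $\ell_r(\lambda)=0$. Replace the $n-r$ largest entries by their average $a$, and the others by their average $a'$. By Lemma~\ref{cone}(4) we remain in $\Gamma_p$. Since $(n-r)a+Kra'=0<(n-r)a+ra'$, we have $a>0$, and the new vector is $a\,\xi_r(\vartheta_r)$.

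Let $k=\lfloor p\rfloor$. By~\eqref{small}, the $k$-th largest entry of $\xi_r(\vartheta_r)$ is $1$. So by~\eqref{twovalued}, $P_r(\cdot\,;\vartheta_r)$ is positive at $0,1,\dots,k$ and at $p$. But $z_r(\vartheta_r)\leq p$. Hence $z_r(\vartheta_r)$ lies strictly between two consecutive points of this list. As it is a simple zero, there is a second zero between the same two points. These two zeros are not separated by an integer, which is impossible.
\end{proof}

\begin{lem}\label{pointwise}
Let $k=\lfloor p_0\rfloor$. If $H\in\Gamma_k$ and $\M(H)\leq1$, then
\[ W_{p_0}(H)_+\leq C(n,K,m)\one_{\{\M(H)>0\}}. \]
\end{lem}

\begin{proof}
Since $p_0$ depends continuously on $K$, we can choose $K'>K$ whose exponent is still less than $k+1$. By Lemma~\ref{inclusion}, the corresponding operator $\M'$ is non-negative on $\Gb_{k+1}$. By~\eqref{Mformula}, $\M=\theta\M'+(1-\theta)\tr$ with $\theta=\frac{K-1}{K'-1}<1$. Also, $\tr H\geq|H|$ on $\Gb_2\supset\Gb_{k+1}$. Hence $\M>0$ on $\Gb_{k+1}\setminus\{0\}$. Since $\sigma_{k+1}<0$ on $\Gb_k\setminus\Gb_{k+1}$, compactness gives $c>0$ such that every $H\in\Gb_k$ satisfies
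\[ \M(H)\geq c|H|\qquad\text{or}\qquad\sigma_{k+1}(H)\leq-c|H|^{k+1}. \]

Now suppose that $W_{p_0}(H)>0$. Then $H\in\Gamma_{p_0}$, by Lemma~\ref{cone}(1) if $p_0>k$ and by assumption if $p_0=k$. So $\M(H)>0$ by Lemma~\ref{inclusion}. In the first alternative above, $|H|\leq1/c$. In the second, \eqref{size} gives $0<C|H|^{p_0}-c|H|^{k+1}$, so again $|H|\lesssim1$. In either case $W_{p_0}(H)\lesssim1$.
\end{proof}

These lemmas give us barriers. For the rest of this section and in the next, $B=B(0,1)$.

\begin{lem}\label{barrier}
Let $E\subset B$ be open, and let $h\in C_c^\infty(E)$ with $0\leq h\leq1$. Let $w$ be the solution of $\M(D^2w)=h$ in $3B$ given by {\rm(E1)}. Then $w\leq0$, and
\[ \max_{3B}|w|\lesssim\gamma(|E|),\qquad\max_{|x|=2}|w|\lesssim|E|^{\frac1{p_0}}. \]
\end{lem}

\begin{proof}
By the maximum principle, $\frac1{2n}(|x|^2-9)\leq w\leq0$, and $w$ attains its minimum at a point of $\overline B$. Lemmas~\ref{aleks} and~\ref{pointwise} show that if $|x_0|\leq1$ and $w\leq-M$ on $B(x_0,\varrho)\subset 3B$, then
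\begin{equation}\label{key}
M\lesssim|E|^{\frac1{p_0}}I_{p_0}(\varrho,4).
\end{equation}

Let $M=\max|w|=-w(x_0)$ with $|x_0|\leq1$. We may assume that $M>0$. Since $M\leq\frac94$, we can apply (E2) to $M^{-1}w(x_0+\sqrt M\,\cdot)$ and get $w\leq-\frac M2$ on $B(x_0,c\sqrt M)$. By~\eqref{key},
\[ M\lesssim|E|^{\frac1{p_0}}\cdot\begin{cases}1,&p_0>\frac n2,\\ \log(e+M^{-1}),&p_0=\frac n2,\\ M^{1-\frac n{2p_0}},&p_0<\frac n2.\end{cases} \]
In each case $M\lesssim\gamma(|E|)$. (In the second, we need only consider $M\geq|E|^{2/n}$.)

Now let $M=\min_{|x|=2}|w|$. Since $w$ is subharmonic, $w\leq-M$ on $2B$, and~\eqref{key} gives $M\lesssim|E|^{1/p_0}$. Since $h=0$ outside $B$, we can apply (E3) along the sphere to get $\max_{|x|=2}|w|\lesssim M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main0}]
After a translation and dilation, $\Omega\subset B$. Fix open sets $\Omega'\Subset\Omega''\Subset\Omega$. We first show that for any function $u$ that is $C^2$ near $\overline{\Omega''}$,
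\begin{equation}\label{smooth}
\sup_{\Omega'}u\leq\max_{\partial\Omega'}u+C\mathcal N(F),\qquad F=\M(-D^2u)_+\one_{\Omega''}.
\end{equation}
For $j\in\mathbb Z$ let $E_j=\{F>2^j\}$. This set is open, and it is empty for large $j$. Choose $h_j\in C_c^\infty(E_j)$ with $0\leq h_j\leq1$ and $h_j=1$ on $\overline{\Omega'}\cap\{F\geq2^{j+1}\}$, and let $w_j$ be the corresponding function from Lemma~\ref{barrier}. For $J\in\mathbb N$ set
\[ w=2^{1-J}\,\frac{|x|^2-9}{2n}+\sum_{j\geq-J}2^{j+2}w_j\leq0. \]
By superadditivity, $\M(D^2w)\geq2^{1-J}+\sum_{j\ge -J}2^{j+2}h_j\geq F$ in $\Omega'$. If $\tilde Q(x)$ attains the minimum in the definition of $\M(-D^2u(x))$, it follows that $\tr(\tilde QD^2(u+w))\geq0$ in $\Omega'$. By the maximum principle and Lemma~\ref{barrier},
\[ \sup_{\Omega'}u-\max_{\partial\Omega'}u\leq\max|w|\lesssim2^{-J}+\sum_j2^j\gamma(|E_j|)\lesssim2^{-J}+\mathcal N(F). \]
Letting $J\to\infty$ gives~\eqref{smooth}.

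Now let $u$ be as in the theorem, and let $u_\epsilon$ be its mollifications. Almost everywhere in $\Omega''$,
\[ \M(-D^2u_\epsilon)\leq-\tr(QD^2u_\epsilon)\leq|f|+C|D^2u_\epsilon-D^2u|. \]
The last term tends to $0$ in $L^p(\Omega'')$. Hence, by~\eqref{smooth} and Lemma~\ref{orlicz}, $\sup_{\Omega'}u\leq\max_{\partial\Omega'}u+C\mathcal N(f)$. Letting $\Omega'$ increase to $\Omega$, we get~\eqref{b0}. Lemma~\ref{orlicz} then gives~\eqref{b1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pucci}]
The matrix $Q/\alpha$ satisfies Hypothesis~\ref{hyp} with $m=1$ and $K=\frac1\alpha-(n-1)$, and then $p_0=\frac{nK}{K+n-1}=n(1-(n-1)\alpha)$. If $\operatorname{diam}\Omega=1$, the result follows from~\eqref{b0} and Lemma~\ref{orlicz}. The general case follows by dilation.
\end{proof}

\section{Proof of Theorem \ref{main1}}\label{section:main1}

We prove~\eqref{ainfty} here and its sharpness in the next section. By scaling and outer regularity, we may assume that $B=B(0,1)$ and that $E$ is open and non-empty. Let $h$ and $w$ be as in Lemma~\ref{barrier}, and take $\kappa=C|E|^{1/p_0}$ such that $|w|\leq\kappa$ on the sphere $|x|=2$. The function
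\[ \psi=w+\kappa(8-|x|^2) \]
satisfies $\psi\geq3\kappa$ for $|x|=2$ and $\psi=-\kappa$ for $|x|=3$. Further, $\tr(QD^2\psi)\geq h-2nK\kappa$ a.e.\ in $3B$.

Fix a smooth convex function $G$ with $G(t)=0$ for $t\leq0$ and $G(t)=t-\frac\kappa2$ for $t\geq\kappa$. Define $\varphi=\psi-\frac\kappa2$ in $2B$ and $\varphi=G(\psi)$ in $3B\setminus2B$. Then $\varphi\in C_c^2(3B)$. In $3B\setminus2B$ we have $h=0$ and
\[ \tr(QD^2\varphi)\geq G'(\psi)\tr(QD^2\psi)\geq-2nK\kappa. \]
Thus $\tr(QD^2\varphi)\geq h-2nK\kappa$ a.e.\ in $3B$. Using $\varphi$ as a test function, we get
\[ \int_Ehv\,dx\leq2nK\kappa\int_{3B}v\,dx\lesssim|E|^{\frac1{p_0}}\int_{3B}v\,dx. \]
Taking the supremum over $h$ gives~\eqref{ainfty}. The weak-type bound follows by choosing $E=\{x\in B:v(x)>t\}$.

\section{Theorems \ref{main0} and \ref{main1} are sharp}\label{section:sharp}

Part (1) of Example~\ref{example} uses the classical radial matrix
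\[ Q=I+(K-1)\frac{x\otimes x}{|x|^2}. \]
For radial $u$ we have $\tr(QD^2u)=Ku''+\frac{n-1}tu'$, and $\frac{n-1}K=\frac n{p_0}-1$ when $m=1$. So if $f$ is radial and bounded, then
\[ u(x)=\frac1K\int_{|x|}^1t^{1-\frac n{p_0}}\int_0^ts^{\frac n{p_0}-1}f(s)\,ds\,dt \]
is a $C^{1,1}$ solution of~\eqref{dp}. For $f=\one_{B(0,\varrho)}$ we get $u(0)=\frac{p_0}{nK}\varrho^{n/p_0}I_{p_0}(\varrho,1)\approx\gamma(\varrho^n)$. The claim follows by writing $f$ as the integral of the indicators of its superlevel sets.

For part (2) we need non-radial examples. We use the following standard realization of laminates (cf.~\cite{CFM}).

\begin{lem}\label{laminate}
Let $H_0,\dots,H_L$ be a martingale of diagonal matrices on a finite probability space. Suppose that $H_0$ is constant, and that the $l$-th step changes only one diagonal entry $i(l)$. Given a bounded open set $D$, a continuous function $G$ and $\epsilon>0$, there exists $\varphi\in C_c^\infty(D)$ with $|\varphi|\leq\epsilon$ and
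\[ \frac1{|D|}\int_DG(H_0+D^2\varphi)\,dx\leq\mathbb E\,G(H_L)+\epsilon. \]
\end{lem}

\begin{proof}
We use induction on $L$; the case $L=0$ is trivial. Write $H_1=H_0+Xe_i\otimes e_i$, where $\mathbb EX=0$. Take a periodic step function with the same distribution as $X$ and mollify it slightly. The result has mean zero, so it equals $\Theta''$ for a smooth periodic function $\Theta$. Let $\chi\in C_c^\infty(D)$ with $0\leq\chi\leq1$ be equal to $1$ on an open set of nearly full measure, and put $\varphi_1=j^{-2}\chi(x)\Theta(jx_i)$.

For large $j$, $\varphi_1$ is uniformly small and $|D^2\varphi_1|\leq\max|X|+1$. For each value $c$ of $X$, we have $D^2\varphi_1=c\,e_i\otimes e_i$ on an open set $D_c$, and $|D_c|/|D|$ can be made arbitrarily close to $\mathbb P(X=c)$. In each $D_c$, add to $\varphi_1$ the function given by the induction hypothesis for the martingale conditioned on $X=c$.
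\end{proof}

\begin{lem}\label{staircase}
Let $A(t)=t^{p_0}\log(e+t)^q$ with $0\leq q<p_0-1$, let $D$ be a ball or cube, and let $\epsilon>0$. There exist $\varphi\in C_c^\infty(D)$ with $|\varphi|\leq\epsilon$, and a smooth matrix $Q$ that satisfies Hypothesis~\ref{hyp} and equals $I$ near $\partial D$, such that
\[ \big\|\big(\tr(Q(I+D^2\varphi))\big)_+\big\|_{L^A(D)}\leq\epsilon. \]
\end{lem}

\begin{proof}
Let $r$ attain the maximum in~\eqref{p0}. For small $\delta>0$ put $\vartheta=\vartheta_r+\delta$, $b=\frac1\vartheta-1$ and $z=z_r(\vartheta)$. By~\eqref{markov}, $z\geq p_0+2c\delta$ for some $c>0$. All constants below are independent of $\delta$ and of a second small parameter $\eta\in(0,\frac12)$.

Define a Markov chain $Y_j\in\{1,-b\}^n$ with $Y_0=\e$ as follows. At each step every coordinate, independently with probability $\eta$, is replaced by a fresh random variable that equals $-b$ with probability $\vartheta$ and $1$ otherwise. This variable has mean zero. So if $s_j=(1-\eta)^{-j}$, then $H_j=s_j\diag(Y_j)$ is a martingale. Let $N_j$ be the number of negative coordinates of $Y_j$, and let $\tau$ be the first time that $N_j\geq r$. By~\eqref{Mformula} and the definition of $\vartheta_r$,
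\begin{equation}\label{stopped}
\M(H_\tau)\leq s_\tau(n-r-Krb)\lesssim\delta s_\tau.
\end{equation}

To estimate $\tau$, let $V(N)=P_N(z;\vartheta)$ for $0\le N\leq r$ and $V(N)=0$ for $N>r$. Then $V(r)=0$, and by interlacing, $V(N)\approx1$ for $N<r$. The probability that two coordinates change in one step is $O(\eta^2)$. Hence for $N<r$, by~\eqref{rec},
\begin{align*}
\mathbb E[V(N_{j+1})\mid N_j=N]
&=V(N)+\eta(n-N)\vartheta\,\big(V(N+1)-V(N)\big)\\
&\qquad+\eta N(1-\vartheta)\big(V(N-1)-V(N)\big)+O(\eta^2)\\
&=(1-\eta z)V(N)+O(\eta^2).
\end{align*}
Fix $\eta=\eta(\delta)$ so small that this is at most $(1-\eta)^{p_0+c\delta}V(N)$. By iteration, $\mathbb P(\tau>j)\lesssim s_j^{-p_0-c\delta}$. Since $s_{j+1}\leq2s_j$, we get $\mathbb P(s_\tau>t)\lesssim t^{-p_0-c\delta}$ for $t\geq1$. Therefore
\[ \mathbb E\,A(s_\tau)\lesssim1+\int_1^\infty t^{-1-c\delta}\log(e+t)^q\,dt\lesssim\delta^{-1-q}. \]

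Let $G(H)=A(2\M(H)_+/\epsilon)$. By~\eqref{stopped}, for $J\in\mathbb N$,
\[ \mathbb E\,G(H_{\min(\tau,J)})\leq C(\epsilon)\big(\delta^{p_0-1-q}+A(s_J)s_J^{-p_0-c\delta}\big). \]
Choose $\delta$ small and then $J$ large so that this is less than $|D|^{-1}$. If we update the coordinates one at a time, the stopped martingale has the form required in Lemma~\ref{laminate}. We thus obtain $\varphi\in C_c^\infty(D)$ with $|\varphi|\leq\epsilon$ and $\|\M(I+D^2\varphi)_+\|_{L^A(D)}\leq\frac\epsilon2$.

Finally, the matrices in Hypothesis~\ref{hyp} form a convex set, and the minimum defining $\M(I)$ is attained at $I$. So a partition of unity gives a smooth $Q$, equal to $I$ near $\partial D$, such that $\tr(Q(I+D^2\varphi))$ is uniformly as close to $\M(I+D^2\varphi)$ as we wish.
\end{proof}

We can now complete Example~\ref{example}(2). If $p_*=p_0$, apply Lemma~\ref{staircase} with $D=B(0,1)$, and let
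\[ u=\tfrac12(1-|x|^2)-\varphi,\qquad f=\big(\tr(Q(I+D^2\varphi))\big)_+. \]
Then $u$ is a smooth subsolution of~\eqref{dp} with $u(0)\geq\frac12-\epsilon$, while $\|f\|_{L^A(\Omega)}\leq\epsilon$. If instead $p_*=\frac n2>p_0$, then $n\geq3$, and~\eqref{b1} already fails for $Q=I$ when $q<\frac n2-1$. This is the example in~\cite[Section~5]{CR}, which uses truncations of $f=|x|^{-2}\log(e+|x|^{-1})^{-1}$.

It remains to show that~\eqref{ainfty} is sharp. If it held with a power larger than $\frac1{p_0}$, then for $B=B(0,1)$ we would have
\[ \|v\|_{L^{p_0'}(B)}\lesssim\int_{3B}v\,dx \]
for every non-negative adjoint solution on $\rn$. Fix a cube $D\subset B$, apply Lemma~\ref{staircase} with $q=0$, and extend $Q$ periodically. Since $Q$ is smooth, there is a positive periodic adjoint solution $v$, namely the invariant density of the operator on the torus~\cite[Chapter~3]{BLP}. By H\"older's inequality and periodicity,
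\[ n\int_Dv\,dx\leq\int_Dv\tr Q\,dx=\int_Dv\tr(Q(I+D^2\varphi))\,dx\leq\epsilon\|v\|_{L^{p_0'}(B)}\lesssim\epsilon\int_Dv\,dx. \]
This is impossible for small $\epsilon$, and the proof of Theorem~\ref{main1} is complete.

\begin{thebibliography}{99}

\bibitem{AIM} K.~Astala, T.~Iwaniec and G.~Martin, Pucci's conjecture and the Alexandrov inequality for elliptic PDEs in the plane, \emph{J. Reine Angew. Math.} 591 (2006), 49--74.

\bibitem{BM} A.~Baernstein II and S.~Montgomery-Smith, Some conjectures about integral means of $\partial f$ and $\bar\partial f$, in \emph{Complex Analysis and Differential Equations (Uppsala, 1997)}, Uppsala University, 1999.

\bibitem{BLP} A.~Bensoussan, J.-L.~Lions and G.~Papanicolaou, \emph{Asymptotic Analysis for Periodic Structures}, North-Holland, 1978.

\bibitem{Bu} D.~L.~Burkholder, Boundary value problems and sharp inequalities for martingale transforms, \emph{Ann. Probab.} 12 (1984), 647--702.

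\bibitem{CC} L.~Caffarelli and X.~Cabr\'e, \emph{Fully Nonlinear Elliptic Equations}, Amer. Math. Soc., 1995.

\bibitem{Ci} A.~Cianchi, Strong and weak type inequalities for some classical operators in Orlicz spaces, \emph{J. London Math. Soc.} 60 (1999), 187--202.

\bibitem{CFM} S.~Conti, D.~Faraco and F.~Maggi, A new approach to counterexamples to $L^1$ estimates: Korn's inequality, geometric rigidity, and regularity for gradients of separately convex functions, \emph{Arch. Ration. Mech. Anal.} 175 (2005), 287--300.

\bibitem{CR} D.~Cruz-Uribe and S.~Rodney, Bounded weak solutions to elliptic PDE with data in Orlicz spaces, \emph{J. Differential Equations} 297 (2021), 409--432.

\bibitem{FS} E.~Fabes and D.~Stroock, The $L^p$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations, \emph{Duke Math. J.} 51 (1984), 997--1016.

\bibitem{F} D.~Faraco, Milton's conjecture on the regularity of solutions to isotropic equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 20 (2003), 889--909.

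\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{KT} H.-J.~Kuo and N.~S.~Trudinger, New maximum principles for linear elliptic equations, \emph{Indiana Univ. Math. J.} 56 (2007), 2439--2452.

\bibitem{Mi} J.~Milnor, \emph{Morse Theory}, Princeton University Press, 1963.

\bibitem{P1} C.~Pucci, Operatori ellittici estremanti, \emph{Ann. Mat. Pura Appl.} 72 (1966), 141--170.

\bibitem{P2} C.~Pucci, Limitazioni per soluzioni di equazioni ellittiche, \emph{Ann. Mat. Pura Appl.} 74 (1966), 15--30.

\bibitem{Sv} V.~\v Sver\'ak, New examples of quasiconvex functions, \emph{Arch. Rational Mech. Anal.} 119 (1992), 293--300.

\bibitem{Sz} G.~Szeg\H o, \emph{Orthogonal Polynomials}, 4th ed., Amer. Math. Soc., 1975.

\bibitem{T} N.~S.~Trudinger, Remarks on the Pucci conjecture, \emph{Indiana Univ. Math. J.} 69 (2020), 109--118.

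\bibitem{TW} N.~S.~Trudinger and X.-J.~Wang, Hessian measures II, \emph{Ann. of Math.} 150 (1999), 579--604.

\bibitem{W} X.-J.~Wang, The $k$-Hessian equation, in \emph{Geometric Analysis and PDEs}, Lecture Notes in Math. 1977, Springer, 2009, 177--252.

\end{thebibliography}

\end{document}
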